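# A uniform sub-Weyl bound for Hecke $L$-functions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Jutila and Motohashi [18] bounded the Hecke $L$-functions of the full modular group on the critical line by $(\kappa_j+t)^{1/3+\varepsilon}$ and $(k+t)^{1/3+\varepsilon}$, uniformly in the cusp form. We shall pass below the exponent $\frac13$ while keeping the uniformity: there is an absolute constant $\delta>0$ such that

$$H_j(\tfrac12+it)\ll(\kappa_j+t)^{1/3-\delta},\qquad t\ge\kappa_j^{3/2-\delta},\tag{1.1}$$

$$H_{j,k}(\tfrac12+it)\ll(k+t)^{1/3-\delta},\qquad t\ge k^{3/2-\delta}.\tag{1.2}$$

Outside a very thin set of forms, the saving is explicit and the threshold $\frac32$ drops to $\frac43$. For smaller $t$, and in particular at the central point, we obtain nothing new.

We use the notation of [18], but treat both kinds of forms together. Thus $f$ is either a real analytic Hecke eigenform $\psi_j$, with Laplace eigenvalue $\frac14+\kappa_j^2$, or a holomorphic one $\psi_{j,k}$, of weight $2k$. Its Hecke eigenvalues $\tau_f(n)$ are real, $H_f(s)=\sum\tau_f(n)n^{-s}$, and

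$$\tau_f(m)\tau_f(n)=\sum_{q|(m,n)}\tau_f(mn/q^2).\tag{1.3}$$

In the two cases we put, respectively,

$$\nu_f=\kappa_j,\qquad \Lambda_f=\kappa_j^2,\qquad \alpha_f=|\varrho_j(1)|^2/\cosh(\pi\kappa_j),$$

$$\nu_f=k,\qquad \Lambda_f=-(k-\tfrac12)^2,\qquad \alpha_f=16(4\pi)^{-2k-1}(2k-1)!\,|\varrho_{j,k}(1)|^2,$$

where $\varrho_j(1)$, $\varrho_{j,k}(1)$ are the first Fourier coefficients of the forms of unit norm. The last weight is twice the $\alpha_{j,k}$ of [18]. We have $\alpha_f\gg\nu_f^{-\varepsilon}$, by Iwaniec [14] and its holomorphic analogue.

For a fixed form, the Weyl bound $t^{1/3+\varepsilon}$ is due to Good [8] and Meurman [20]. Ivić [13] obtained its counterpart in $\kappa_j$ at $t=0$. The theorem of [18] is that

$$H_f(\tfrac12+it)\ll(\nu_f+t)^{1/3+\varepsilon},\qquad t\ge0.\tag{1.4}$$

Its proof distinguishes a lower, an intermediate and an upper range, separated by $t=\nu_f^{2/3}$ and $t=\nu_f^{3/2}$. The upper range rests on the mean square

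$$\sum_{K\le\nu_f\le K+G}\alpha_f|H_f(\tfrac12+it)|^2\ll(GK+t^{2/3})^{1+\varepsilon},\qquad 1\le G\le K,\tag{1.5}$$

which is due to Jutila [17] for real analytic forms and is [18, (1.33)] for holomorphic ones.

For a fixed form, after a preprint of Munshi [21], the exponent $\frac13-\frac1{174}$ was obtained by Holowinsky, Munshi, Sharma and Streipel [11]. That is smaller than our exponents, but the implied constant depends on $f$. As far as we know, (1.4) and (1.5) have remained the best uniform estimates in the ranges considered here.

**Theorem 1.** *There is an absolute constant $\delta>0$ such that (1.1) and (1.2) hold for all Hecke eigenforms, with absolute implied constants.*

This covers the whole upper range and enters the intermediate one. The mean square is improved as well.

**Theorem 2.** *There is an absolute constant $\delta>0$ such that, for $t\ge0$ and $1\le G\le K$,*

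$$\sum_{K\le\nu_f\le K+G}\alpha_f|H_f(\tfrac12+it)|^2\ll(GK+t^{2/3-\delta})^{1+\varepsilon}.$$

The constant $\delta$ is effective but minute. A second argument gives much more, unless the first Hecke eigenvalues of $f$ are abnormally small. Call $f$ *exceptional* if

$$\sum_{\ell\le L}\tau_f(\ell)^2<\frac{L}{\log^2L}\quad\text{for some } L \text{ with } \nu_f^{1/20}\le L\le\nu_f^2.\tag{1.6}$$

This property does not involve $t$.

**Theorem 3.** *There are $O(K^\varepsilon)$ exceptional forms with $\nu_f\le K$. For all other forms we have, uniformly,*

$$H_f(\tfrac12+it)\ll\big(t^{33/100}+t^{1/4}\nu_f^{1/9}\big)t^\varepsilon,\qquad t\ge\nu_f^{4/3}.\tag{1.7}$$

*For exceptional forms (1.7) holds when $t\ge\nu_f^{34}$.*

The bound (1.7) saves a power over (1.4) whenever $t\ge\nu_f^{\theta}$ with a fixed $\theta>\frac43$.

In Section 4 we reduce an amplified mean square to exponential sums over integral matrices of given determinant. This is in the spirit of Bykovskii [4] and Blomer–Harcos [1], and the amplifiers are those of Duke–Friedlander–Iwaniec [6] and Iwaniec [15]. Trivial estimation of these sums returns (1.5). Their phases are about as large as the cube of the entries.

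Section 5 finds cancellation for each small determinant. We factor the matrices, raise the sum over one factor to a high power, and apply an inequality for large families of polynomial phases (Lemma 5). The use of high powers and Taylor expansion goes back to Vinogradov (see [25, Chapter VI]). Factorisation of group elements serves a similar end in Bourgain–Dyatlov [3]. De Faveri and Pandey [5] likewise gain by applying Hölder's inequality to an off-diagonal term.

Section 6 instead exploits the sum over the determinant, viewed as a band matrix. We estimate it by a cubic trace, a device used for Dirichlet polynomials by Guth and Maynard [9].

**Convention.** We may assume that $t$ is large. A small $\varepsilon_0>0$ is fixed, and $\varepsilon$ denotes various positive numbers that tend to $0$ with $\varepsilon_0$. A quantity is *negligible* if it is $O(t^{-A})$ for every fixed $A$. A function of positive variables is *flat* if it is bounded together with each of its derivatives with respect to the logarithms of the variables.

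## 2. Basic identities

Let $F$ and $\Lambda$ be real numbers with

$$t^{3/5}\le F\le t^{4/5},\qquad|\Lambda|\le F^2t^{-4\varepsilon_0}.\tag{2.1}$$

Put $\tau_r(n)=\sum_{ab=n}(a/b)^{ir}$ and

$$h(r)=\exp\big(-(r^2-\Lambda)^2/F^2\big),\qquad h_f=\exp\big(-(\Lambda_f-\Lambda)^2/F^2\big).$$

**Lemma 1.** *For $m,n\ge1$,*

$$\sum_f\alpha_fh_f\tau_f(m)\tau_f(n)+\frac1\pi\int_{-\infty}^\infty\frac{\tau_r(m)\tau_r(n)}{|\zeta(1+2ir)|^2}h(r)\,dr=\delta_{m,n}h_0+\sum_{d\ge1}\frac{S(m,n;d)}d\,\Phi\Big(\frac{4\pi\sqrt{mn}}d\Big),$$

*where $S$ is the Kloosterman sum, $h_0\ll F$ is independent of $m,n$, and*

$$\Phi(x)=\frac{2i}\pi\int_{-\infty}^\infty\frac{rh(r)}{\cosh\pi r}J_{2ir}(x)\,dr+\frac2\pi\sum_{k\ge1}(-1)^k(2k-1)h\big(i(k-\tfrac12)\big)J_{2k-1}(x).\tag{2.2}$$

*Proof.* Multiply Petersson's formula [18, Lemma 2] by $2h(i(k-\frac12))$, sum over $k\ge1$, and add the Bruggeman–Kuznetsov formula [18, Lemma 1]. This gives the identity, with

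$$\pi^2h_0=\int_{-\infty}^\infty r\tanh(\pi r)h(r)\,dr+\sum_{k\ge1}(2k-1)h\big(i(k-\tfrac12)\big)\ll F.\qquad\square$$

The two spectra are combined so that $\Phi(x)$ is negligible for small $x$, even when $\Lambda$ is near $0$.

**Lemma 2.** *If $x\ll Ft^{-\varepsilon_0}$, then $\Phi(x)\ll t^{-A}\min(1,x)$ for every fixed $A$. If $x\gg Ft^{-\varepsilon_0}$, then, up to a negligible error,*

$$\Phi(x)=x^{-1/2}\sum_\pm\int w_\pm(x,\lambda)e^{\pm i\omega(x,\lambda)}\,d\mu(\lambda),\qquad\frac{\partial\omega}{\partial x}=\sqrt{1+4\lambda/x^2}.\tag{2.3}$$

*Here $w_\pm$ are flat in $x$, uniformly in $\lambda$, and $\mu$ is a positive measure of mass $O(F)$ on $|\lambda|\le2F^2t^{-4\varepsilon_0}$.*

*Proof.* Schläfli's integral [26, §6.2] is

$$J_\nu(x)=\frac1{2\pi i}\int_{\infty-\pi i}^{\infty+\pi i}e^{x\sinh w-\nu w}\,dw.$$

Let $\nu=2v\pm2iu$ with $u,v\ge1$, and define $\xi>0$ by $x\sinh\xi=2u$. Take as path the segment joining $\xi-\frac12\pi i$ to $\xi+\frac12\pi i$, together with the horizontal rays to the right of its ends. Since $\cos\theta+|\theta|\le\frac12\pi$ for $|\theta|\le\frac12\pi$, we get

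$$|J_{2v\pm2iu}(x)|\le\exp\big(\pi u-2v\operatorname{arsinh}(2u/x)\big).\tag{2.4}$$

Now move the path in (2.2) to the two curves $r=\pm u-iv$, where $(u,v)$ runs over the boundary of the region $u\ge1$, $v\ge1$, $uv\ge F$. The rapid decay of $h$ in strips about both axes permits this. The function $r/\cosh\pi r$ has residue $(-1)^{k-1}(k-\frac12)/\pi$ at $r=-i(k-\frac12)$, so the poles cancel the sum in (2.2) exactly.

On the new path $|\cosh\pi r|\gg e^{\pi u}$. If $|r|\le Ft^{-\varepsilon_0}$, then $uv=F$, $|h(r)|\le e^4$, and

$$v\operatorname{arsinh}(2u/x)\gg\min(v,F/x)\gg t^{\varepsilon_0}.$$

If $|r|>Ft^{-\varepsilon_0}$, then $|h(r)|\le\exp(-|r|^4/2F^2)$. Also $\exp(-v\operatorname{arsinh}(2u/x))\le\min(1,x)$ throughout. With (2.4), this proves the first assertion.

For the second, put $\lambda=r^2$ or $-(k-\frac12)^2$ in (2.2), and discard the negligible part $|\lambda-\Lambda|>Ft^{\varepsilon_0}$. Then $\lambda/x^2\ll t^{-2\varepsilon_0}$. Apply stationary phase to

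$$J_{2ir}(x)-J_{-2ir}(x)=\frac{2\sinh\pi r}{\pi i}\int_{-\infty}^\infty\cos(x\cosh u)e^{-2iru}du,\qquad J_n(x)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(x\sin u-nu)}du.$$

The critical points are uniformly non-degenerate, and the critical values have $x$-derivative $\pm\sqrt{1+4\lambda/x^2}$. The resulting expansions, which are Debye's, give (2.3). $\square$

## 3. Basic inequalities

**Lemma 3.** *There is a fixed real smooth function $V$, supported in $[\frac12,2]$, such that for $\nu_f\ll t^{4/5}$*

$$|H_f(\tfrac12+it)|^2\ll t^\varepsilon\sum_{Y}\int_{|T-t|\le\log t}\Big|\sum_m\frac{\tau_f(m)}{m^{1/2+iT}}V\Big(\frac mY\Big)\Big|^2dT+t^{-A},$$

*where $Y\le t^{1+\varepsilon}$ runs over powers of $2$.*

*Proof.* The analytic conductor is $\asymp t^2$. Use the approximate functional equation [16, Theorem 5.3] with the factor $e^{u^2}$ and a smooth dyadic partition. Discard the terms beyond $t^{1+\varepsilon}$, move the Mellin integral to $\Re u=\varepsilon_0$, and truncate it at height $\log t$. Stirling's formula and Cauchy's inequality give the assertion. $\square$

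**Lemma 4.** *Let $c,n$ be positive integers, and $J_1,J_2$ intervals of length at most $Hc$, with $H\ge1$. The number of $(a,d)\in J_1\times J_2$ with $ad\equiv n\bmod c$ is*

$$\varrho\,|J_1||J_2|c^{-2}+O(H^2n^2c^{1/2+\varepsilon}),$$

*where $\varrho$, the number of solutions modulo $c$, satisfies $\varphi(c)\le\varrho\le nc$.*

*Proof.* Sorting by $g=(d,c)$, we find

$$\sum_{ad\equiv n\bmod c}e^{2\pi i(h_1a+h_2d)/c}=\sum_{g|(h_1,n,c)}g\,S(h_1n/g^2,h_2;c/g).$$

At $h_1=h_2=0$ this gives the bounds for $\varrho$. In general it is $\ll n^2(h_1,h_2,c)^{1/2}c^{1/2+\varepsilon}$ by Weil's bound, and completion of the sums finishes the proof. $\square$

The next lemma is our main tool. For a real polynomial $P$ in two variables, let $\|P\|$ be the largest modulus of its non-constant coefficients. It is essential that the last exponent in (3.1) does not depend on the degree.

**Lemma 5.** *Fix an integer $\Delta\ge1$. Let $\mathfrak m$ be a positive measure on $[0,1)^2$ such that $\mathfrak m(\mathcal R)=|\mathcal R|+O(t^{-1/8})$ for all rectangles $\mathcal R$ with sides parallel to the axes. Let $\mathcal P$ be a finite set of real polynomials of degree at most $\Delta$, with $\|P\|\le t^2$, and with $\|P-P'\|\ge t^{1/2}$ for $P\ne P'$. Then*

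$$\int\Big|\sum_{P\in\mathcal P}e^{iP}\Big|\,d\mathfrak m\ll_\Delta|\mathcal P|\,t^{-1/(400\Delta)}+t^{41000}.\tag{3.1}$$

*Proof.* Put $J=2\Delta$, $w=\lfloor t^{1/(200\Delta)}\rfloor$ and $W=w^J\asymp t^{1/100}$. For $0\le j\le J$, divide the unit square into squares of side $w^{-j}$, said to have level $j$.

For such a square $S$, let $P_S$ be $P$ transplanted from $S$ to the unit square by translation and dilation. Place two members of $\mathcal P$ in the same *$S$-class* if the non-constant coefficients of their transplants agree after rounding to the nearest multiple of $W$.

At level $0$ every class is a singleton. At level $J$ the coefficients of total degree $i$ are $O(t^2W^{-i})$, so they round to $0$ when $i>200$. There are at most $20300$ other coefficients, and hence at most $t^{40600}$ classes.

Say that $P$ *stops* at a square $S$ of level $j$ if its $S$-class has more than $t^{j/J}$ members, while the corresponding inequality fails for every larger square containing $S$. Then $j\ge1$. For any given point, all but $t^{40601}$ of the polynomials stop at exactly one square containing that point. The others account for the last term of (3.1).

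Let $S$ have level $j\ge1$, let $\mathcal C$ be an $S$-class with $|\mathcal C|>t^{j/J}$, and let $\mathcal C'$ consist of its members that stop at $S$. It suffices to prove

$$\int_S\Big|\sum_{P\in\mathcal C'}e^{iP}\Big|^2d\mathfrak m\ll|S|\,|\mathcal C|^2w^{-1}.\tag{3.2}$$

Indeed $\mathfrak m(S)\ll|S|$, so (3.1) then follows from Cauchy's inequality on summing over $\mathcal C$, $S$ and $j$.

Expand the square in (3.2), and consider first the pairs with $\|P_S-P'_S\|\le w^\Delta$. If $S^*\supset S$ has level $j-1$, then $\|P_{S^*}-P'_{S^*}\|\ll w^{2\Delta}=W$. Given $P$, this confines $P'$ to $O(1)$ of the $S^*$-classes. By the stopping rule, an $S^*$-class that meets $\mathcal C'$ has at most $t^{(j-1)/J}$ members. Hence there are $O(|\mathcal C|^2t^{-1/J})$ such pairs, which is acceptable.

For the remaining pairs, $w^\Delta<\|P_S-P'_S\|\le W$. Partial integration in both variables gives

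$$\int_Se^{i(P-P')}d\mathfrak m=|S|\int_{[0,1]^2}e^{i(P_S-P_S')}+O(W^2t^{-1/8}).$$

We have $\int_{[0,1]^2}e^{iP}\ll_\Delta\|P\|^{-1/\Delta}$ for all real $P$ of degree at most $\Delta$, by [23, Proposition 2.1]. Since $|S|\ge W^{-2}$, both terms are $O(|S|/w)$. This proves (3.2). $\square$

**Lemma 6.** *Let $\chi\in C^3[1,2]$ satisfy $|\chi''|\asymp1$ and $\chi',\chi'''\ll1$. The number of integers $n_1,\dots,n_6\in[N,2N]$ with*

$$\sum(-1)^in_i=0,\qquad\Big|\sum(-1)^i\chi(n_i/N)\Big|\le\vartheta$$

*is $\ll N^\varepsilon(N^3+\vartheta N^5)$.*

*Proof.* By the decoupling theorem of Bourgain and Demeter [2, Theorems 1.1 and 2.2], the mean of

$$\Big|\sum_{N\le n\le 2N}\exp\big(ix_1n/N+ix_2\chi(n/N)\big)\Big|^6$$

over any disc of radius $N^2$ is $O(N^{3+\varepsilon})$. This gives the case $\vartheta\le N^{-2}$. For larger $\vartheta$, sort the triples by $\sum n_i$ and by the interval of length $N^{-2}$ containing $\sum\chi(n_i/N)$, and apply Cauchy's inequality. $\square$

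## 4. Reduction

We first describe the sums to which the problem will be reduced. Let

$$|T-t|\le\log t,\quad1\le N\le t^{1/5},\quad Ft^{-\varepsilon_0}\le X\le t^{9/10},\quad|\lambda|\le2X^2t^{-2\varepsilon_0},\quad M=Nt^2/X^2.\tag{4.1}$$

Let $\psi$ satisfy

$$\psi'(z)=-\frac1z\sqrt{\frac{T^2+\lambda z}{z+1}}.\tag{4.2}$$

For $z\asymp M/N$ and fixed $j\ge1$, we then have

$$\psi^{(j)}(z)=(1+o(1))\,(2Tz^{-1/2})^{(j)},\qquad|\psi^{(j)}(z)|\asymp Xz^{-j}.\tag{4.3}$$

Let $\mathcal I$ be a product of four intervals of positive reals, each with bounded ratio of endpoints, on which $ad\asymp bc\asymp M$. For $N\le n\le2N$ put

$$\Sigma(n)=\sum_{\substack{(a,b,c,d)\in\mathcal I\\ad-bc=n}}(b/c)^{iT}e^{\pm i\psi(bc/n)}.\tag{4.4}$$

The divisor bound gives $\Sigma(n)\ll Mt^\varepsilon$.

Given real numbers $\xi_\ell$ for $\ell\le t^{1/10}$, put $\mathcal A_f=\sum\xi_\ell\tau_f(\ell)$. By (1.3),

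$$\mathcal A_f^2=\sum_n\Xi(n)\tau_f(n),\qquad\Xi(n)=\sum_q\sum_{\ell_1\ell_2=n}\xi_{q\ell_1}\xi_{q\ell_2}.$$

**Lemma 7.** *Under (2.1),*

$$\sum_{|\Lambda_f-\Lambda|\le F}\alpha_f\mathcal A_f^2|H_f(\tfrac12+it)|^2\ll t^\varepsilon F\sum_n\frac{|\Xi(n)|}{\sqrt n}+t^\varepsilon\sum_{e\ge1}\sup\frac{Ft}{X^{3/2}}\sqrt{\frac Ne}\,\frac1M\Big|\sum_{n\in I}\Xi(en)\Sigma(n)\Big|.$$

*The supremum is over the parameters (4.1), the sign, the boxes $\mathcal I$, and the intervals $I\subset[N,2N]$.*

*Proof.* Apply Lemma 3 and fix $Y$, $T$. By positivity we may insert $h_f$, extend the sum to all $f$, and add the continuous spectrum, whose coefficients also satisfy (1.3). We then use (1.3) and Lemma 1.

The diagonal is absorbed by the first term of the assertion. The rest is $\sum_{q,n}\Xi(qn)q^{-1/2-iT}\mathcal O(q,n)$, where

$$\mathcal O(q,n)=\sum_{d,m_1,m_2}\frac{V(qm_1/Y)V(m_2/Y)}{d\sqrt{m_1m_2}}\Big(\frac{m_2}{m_1}\Big)^{iT}S(nm_1,m_2;d)\,\Phi\Big(\frac{4\pi\sqrt{nm_1m_2}}d\Big).$$

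Restrict to $N\le n<2N$ and $D\le d<2D$, and put $X=Y\sqrt{N/q}/D\le t^{6/5}$. By Lemma 2 and Weil's bound, the ranges with $X<Ft^{-\varepsilon_0}$ are negligible in total. In the others we insert (2.3), and fix $\lambda$ and the sign at the cost of a factor $O(F)$.

Open the Kloosterman sum and apply Poisson summation to $m_1$ and $m_2$. The dual frequencies are $b/d$ and $-c/d$, where the integers $b,c$ satisfy

$$(c,d)=1,\qquad bc\equiv-n\bmod d.\tag{4.5}$$

In the Fourier integral substitute $(m_1,m_2)=\frac{d}{4\pi\sqrt n}(xe^{-s},xe^s)$. The expression to be estimated becomes

$$\frac F{\sqrt{NX}}\sum_{b,c,d}\mathcal J,\qquad\mathcal J=\iint w(x,s)e^{i\phi(x,s)}dx\,ds,\tag{4.6}$$

with

$$\phi=2Ts+xg(s)\pm\omega(x,\lambda),\qquad g(s)=\frac{be^{-s}-ce^s}{2\sqrt n}.$$

The weight $w$ is flat in $x,e^s,d,n$, and is supported on $x\asymp X$, $e^s\asymp\sqrt q$. On this support

$$|g|+|g'|\asymp Z:=(|b|q^{-1/2}+|c|q^{1/2})N^{-1/2}.$$

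If $Z$ exceeds a large multiple of $1+t/X$, the gradient of $\phi$ in $(x/X,s)$ is $\gg XZ$. Then $\mathcal J\ll X(XZ)^{-A}$, and all such terms together are negligible.

Let $Z\ll1+t/X$. Put $\varsigma=\min(1,t/X)$, and cut the $s$-range smoothly into pieces whose length is a small multiple of $\varsigma$. Integration by parts in $s$ shows that a piece is negligible unless $-g'\asymp t/X$ on it. Integration by parts in $x$ shows the same unless $|g|\ge\frac12$ somewhere on it. Since $g''=g$, only $O(1)$ pieces remain.

On these pieces use the variables $x/X$ and $s/\varsigma$. All derivatives of $\phi$ of order at least two are $O(t\varsigma)$. The mixed second derivative has size $\asymp t\varsigma$, while the second derivative in $x/X$ is $O(|\lambda|/X)=o(t\varsigma)$. Thus the Hessian determinant has size $\asymp(t\varsigma)^2$, and stationary phase [12, §7.7] gives

$$\mathcal J\ll X/t.\tag{4.7}$$

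The number of triples in question is $\ll t^\varepsilon\sqrt q\,N(1+t/X)^2$. When $bc\ne-n$ this follows from the bound on $Z$ and from $d\mid bc+n$. When $bc=-n$ it follows from $D\le\sqrt N\,t^{1+\varepsilon}/X$. Hence the ranges $X>t^{9/10}$ contribute to $q^{-1/2}\mathcal O(q,n)$ an amount

$$\ll F\sqrt N\,t^{-1/3}\ll F/\sqrt{qn}.$$

This is again absorbed by the first term.

Now let $X\le t^{9/10}$. The integral is negligible unless, somewhere on the support, $-g'\asymp t/X$ and $|g|\le\frac12|g'|$. This forces $b,c>0$ and $bq^{-1/2}\asymp cq^{1/2}\asymp\sqrt M$. With $z=bc/n$ and $s=\frac12\log(b/c)\pm s_1$, we have

$$\phi=T\log(b/c)\pm\big(2Ts_1-x\sqrt z\sinh s_1+\omega(x,\lambda)\big).$$

The bracket has a single critical point. It is given by $x\sqrt z\cosh s_1=2T$ and $\sqrt z\sinh s_1=\sqrt{1+4\lambda/x^2}$, so that $x^2=4(T^2-\lambda)/(z+1)$. The derivative of the critical value with respect to $z$ is $-x\sinh s_1/(2\sqrt z)$, which equals (4.2).

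Stationary phase with parameters [12, Theorem 7.7.6] therefore gives, up to a negligible error,

$$\mathcal J=\frac Xt\,(b/c)^{iT}e^{\pm i\psi(bc/n)}\,W(b,c,d,n),$$

with $W$ flat.

By (4.5) we may write $bc+n=ad$. Remove the condition $(c,d)=1$ by Möbius inversion. A common divisor $q'$ of $c$ and $d$ divides $n$, and dividing $c,d,n$ by it leaves $bc/n$ unchanged. Put $e=qq'$, rename $N/q'$ as $N$, and remove $W$ by partial summation. The factor in front of $\sum\Xi(en)\Sigma(n)$ is then

$$\ll\frac{FX^{1/2}}{t\sqrt{eN}}=\frac{Ft}{X^{3/2}}\sqrt{\frac Ne}\,\frac1M.\qquad\square$$

## 5. Upper range

**Lemma 8.** *There is an absolute constant $\sigma>0$ such that $\Sigma(n)\ll Mt^{-\sigma}$ whenever $n\le t^\sigma$ and $t^{2/3-\sigma}\le X\le t^{2/3+\sigma}$.*

*Proof.* Let $\eta>0$ be a small absolute constant, to be chosen last. Assume that $n\le t^\eta$ and $t^{2/3-\eta}\le X\le t^{2/3+\eta}$, so that $M=t^{2/3+O(\eta)}$. The constants in $O(\eta)$ will never depend on $\eta$.

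Let $A,B,C,D$ be the sizes of $a,b,c,d$. By symmetry and complex conjugation we may suppose that $A\le D$ and $B\le C$. Put $L=C/A$, so that $L^2\asymp(C/B)(D/A)$.

*Unbalanced matrices.* Suppose that $L\ge t^\eta$. Fix $a,b$ and put $g=(a,b)$, a divisor of $n$. Then $c$ runs through $O(Lg)$ consecutive terms of a progression with difference $a/g$. By (4.3), the $j$-th derivative of the phase with respect to the index has size $\asymp t(Lg)^{-j}$.

Since $t^\eta\le Lg\le t$, there is a $j$ with $2\le j\ll1/\eta$ for which this size lies between $(Lg)^{-3/2}$ and $(Lg)^{-1/2}$. Van der Corput's estimate [25, Theorems 5.9 and 5.13] then bounds the sum by $O((Lg)^{1-\eta'})$, with $\eta'>0$ depending only on $\eta$. There are $O(AB/g^2)$ pairs $a,b$ for each $g$. Hence

$$\Sigma(n)\ll Mt^{-\eta\eta'}\log t.\tag{5.1}$$

From now on $L<t^\eta$, and all four entries are $t^{1/3+O(\eta)}$.

*Factorisation.* Put $Q=t^{1/30}$. A fraction lying strictly between $b/d$ and $a/c$ has denominator at least $d/n>Q$. So there are consecutive Farey fractions of order $Q$ with $p'/q'\le b/d<a/c\le p/q$, and

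$$\begin{pmatrix}a&b\\c&d\end{pmatrix}=\beta\begin{pmatrix}a_1&b_1\\c_1&d_1\end{pmatrix},\qquad\beta=\begin{pmatrix}p&p'\\q&q'\end{pmatrix}\in\mathrm{SL}_2(\mathbb Z).\tag{5.2}$$

The second factor has non-negative entries and determinant $n$, and a factorisation of this kind is unique. Put $y=a_1/c_1$.

Let $H=t^{C_0\eta}$. We discard the matrices with $\min(q,q')<Q/H$ or $y\notin[H^{-2},H^2]$. In the first case $a/c$ lies within $2/(q_0Q)$ of a fraction with denominator $q_0<Q/H$. If only the second case occurs, then $a/c=(py+p')/(qy+q')$ lies within $1/(Hqq')$ of an end of its Farey interval.

Thus, in each unit interval, the discarded values of $a/c$ lie in $O(Q^2)$ intervals of total length $O(1/H)$. Each pair $(a,c)$ belongs to at most $t^{O(\eta)}$ matrices. So for a suitable absolute $C_0$ we have discarded $O(Mt^{-\eta})$ terms.

In the remaining terms, $\beta$ belongs to a set $\mathcal B$ of at most $Q^2t^{O(\eta)}$ matrices with entries $Qt^{O(\eta)}$. The second factor has entries $t^{3/10+O(\eta)}$. Put

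$$U=t^{3/5},\qquad u=c_1d_1/U,\qquad y^*=b_1/d_1=y-n/(Uu).$$

Then $y$ and $u$ are $t^{O(\eta)}$, and

$$a=c_1(py+p'),\quad b=d_1(py^*+p'),\quad c=c_1(qy+q'),\quad d=d_1(qy^*+q').\tag{5.3}$$

In particular, $bc$ depends only on $\beta$, $y$ and $u$.

We now separate the two factors. After subtracting a constant from $\psi$ and applying a smooth cutoff outside the range that occurs in (4.4), we may assume that $\psi^{(j)}(z)\ll Xz^{-j}$ for all $z>0$. Next, smooth the indicator of $\mathcal I$ between consecutive integers and apply Mellin inversion. At the cost of a factor $O(\log^4t)$ and a negligible error, this replaces the indicator by $a^{iv_1}b^{iv_2}c^{iv_3}d^{iv_4}$ with $|v_i|\le t^{1/2}$.

By (5.3), it remains to estimate

$$\sum_{c_1}\ \sum_{a_1d_1\equiv n\bmod c_1}|\mathcal T(y,u)|,\qquad\mathcal T=\sum_{\beta\in\mathcal B}e^{i\phi_\beta},\tag{5.4}$$

where

$$\phi_\beta(y,u)=T\log\frac{py+p'}{qy+q'}+E_\beta(y,u).\tag{5.5}$$

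Each derivative of $E_\beta$ of fixed positive order is $\ll t^{2/3+O(\eta)}$.

*Separation of the phases.* Put

$$R=10^6,\qquad\rho=t^{-1/(100R)},\qquad\Delta=200R,$$

and tile the range of $(y,u)$ with squares of side $\rho$. Call an $R$-element subset $\mathbf b$ of $\mathcal B$ *spaced* if the ratios $q'/q$ of its members differ pairwise by at least $\rho$. Write $\phi_{\mathbf b}=\sum_{\beta\in\mathbf b}\phi_\beta$. At most $\rho Q^2t^{O(\eta)}$ members of $\mathcal B$ have $q'/q$ in a given interval of length $2\rho$. Therefore

$$\mathcal T^R=R!\sum_{\mathbf b\ \mathrm{spaced}}e^{i\phi_{\mathbf b}}+O(\rho\,Q^{2R}t^{O(\eta)}).\tag{5.6}$$

We claim that, for distinct spaced sets $\mathbf b,\mathbf b'$ and each of our squares $S$,

$$\max_S|\partial_y(\phi_{\mathbf b}-\phi_{\mathbf b'})|\ge t^{7/10}.\tag{5.7}$$

By (5.5), $\partial_y\phi_{\mathbf b}=T\,G_{\mathbf b}(y)+O(t^{2/3+O(\eta)})$, where

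$$G_{\mathbf b}(y)=\sum_{\beta\in\mathbf b}\Big(\frac1{y+p'/p}-\frac1{y+q'/q}\Big).$$

The two poles belonging to $\beta$ determine $\beta$. Their distance is $1/(pq)$, which is much less than $\rho$. Hence $G_{\mathbf b}$ determines $\mathbf b$, and $G=G_{\mathbf b}-G_{\mathbf b'}$ has a pole $y_0$ with non-zero integral residue.

Let $\Pi$ be the monic polynomial whose roots are the poles of $G$; its degree is at most $4R$. At most three other poles lie within $\rho/3$ of $y_0$. As the poles are distinct fractions with denominators $Qt^{O(\eta)}$, each of these three is at distance at least $Q^{-2}t^{-O(\eta)}$ from $y_0$. So the polynomial $\Pi G$ satisfies

$$|(\Pi G)(y_0)|\ge|\Pi'(y_0)|\ge Q^{-6}\rho^{4R}t^{-O(\eta)}.$$

Its degree is less than $4R$. By Lagrange interpolation, its modulus is at least $Q^{-6}\rho^{8R}t^{-O(\eta)}$ somewhere on the $y$-side of $S$. There $|\Pi|\le t^{O(\eta)}$, so that $|TG|\ge t^{18/25-O(\eta)}$. This dominates the contribution of the $E_\beta$, and (5.7) follows.

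*Conclusion.* Fix $c_1$ and $S$, and transplant $S$ to the unit square. Since $\rho^\Delta=t^{-2}$, each $\phi_{\mathbf b}$ agrees with its Taylor polynomial of degree $\Delta$ to within $O(t^{-1/2})$ in the $C^1$ norm. By (5.5) and (5.7), these polynomials satisfy the hypotheses of Lemma 5.

By Lemma 4, the number of solutions of $a_1d_1\equiv n\bmod c_1$ with $(y,u)$ in a rectangle $\mathcal R\subset S$ is

$$Z_0\big(|\mathcal R|+O(t^{-1/7})\big),\qquad Z_0=t^{3/10+O(\eta)},$$

with $Z_0$ independent of $\mathcal R$. So the counting measure of these points, divided by $Z_0\rho^2$, may serve as $\mathfrak m$.

Now $Q^{2R}>t^{66000}$. By (5.6) and Lemma 5,

$$\int|\mathcal T|^Rd\mathfrak m\ll Q^{2R}t^{-1/(400\Delta)+O(\eta)}.$$

Apply Hölder's inequality, and sum over $S$ and $c_1$. This shows that (5.4) is

$$\ll t^{3/5}Q^2\,t^{-1/(400\Delta R)+O(\eta)}=Mt^{-1/(400\Delta R)+O(\eta)}.$$

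We finally fix $\eta$ so small that this is $O(Mt^{-2\eta})$. Together with (5.1), this proves the lemma for any sufficiently small $\sigma$. $\square$

Suppose that $F\ge t^{2/3-\sigma/2}$ and $n\le t^\sigma$. Use Lemma 8 when $X\le t^{2/3+\sigma}$, and the trivial bound otherwise. This gives

$$\frac{Ft}{X^{3/2}}\frac{|\Sigma(n)|}M\ll t^\varepsilon\big(t^{1-\sigma}F^{-1/2}+Ft^{-3\sigma/2}\big).\tag{5.8}$$

*Proof of Theorem 2.* In view of (1.5), we may assume that $GK\le t^{2/3}$. Apply Lemma 7 with $\mathcal A_f=1$, $\Lambda=\pm K^2$ and

$$F=\max\big(GKt^{2\varepsilon_0},\,t^{2/3-\sigma/2}\big).$$

The two windows contain all $f$ with $K\le\nu_f\le K+G$. By (5.8), each contributes $O(Ft^\varepsilon)$. $\square$

*Proof of Theorem 1.* Let $\nu_f\le t^{2/3+\sigma/9}$. Take $\Lambda=\Lambda_f$, $F=t^{2/3+\sigma/8}$ and $P=t^{\sigma/5}$. Put $\xi_\ell=\operatorname{sgn}\tau_f(\ell)$ if $\ell=p$ or $p^2$ for a prime $p\in[P,2P]$, and $\xi_\ell=0$ otherwise.

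Since $\tau_f(p)^2-\tau_f(p^2)=1$, we have $\mathcal A_f\gg P/\log P$. Moreover, $\Xi$ is supported on $n\le16P^4$, and

$$\sum|\Xi(n)|n^{-1/2}\ll P,\qquad\sum|\Xi(n)|\ll P^2.$$

Keep only the term $f$ in Lemma 7. By (5.8),

$$|H_f(\tfrac12+it)|^2\ll t^\varepsilon\big(F/P+P^2t^{2/3-\sigma}\big)\ll t^{2/3-3\sigma/40+\varepsilon}.$$

The theorem follows with $\delta=\sigma/30$. $\square$

## 6. Intermediate range

**Lemma 9.** *Under (4.1), for any complex numbers $\theta(n)$ with $|\theta(n)|\le1$,*

$$\sum_{N\le n\le2N}\theta(n)\Sigma(n)\ll t^\varepsilon MN\Big(\frac1{N^2}+\frac1{X^{1/3}}+\frac NM+\frac{X^{1/2}}M\Big)^{1/6}.$$

*Proof.* Group the terms by $m=bc$ and $m'=ad$. The sum becomes $\sum u(m)\mathcal K(m,m')v(m')$, where $u,v\ll t^\varepsilon$, the variable $m$ runs over an interval on which $m\asymp M$, and

$$\mathcal K(m,m+n)=\theta(n)e^{\pm i\psi(m/n)}\qquad(N\le n\le2N).$$

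All other entries of $\mathcal K$ are zero.

Split the rows into $O(M/N)$ blocks $\mathcal K_i$ of at most $N$ consecutive rows. Each block meets $O(N)$ columns. So the sum is $\ll t^\varepsilon N\sum_i\|\mathcal K_i\|$, where the norm is the operator norm.

Choose unit vectors $x_i$, supported on the respective blocks, with $\langle\mathcal K\mathcal K^*x_i,x_i\rangle=\|\mathcal K_i\|^2$. They are orthonormal, so Jensen's inequality gives $\sum\|\mathcal K_i\|^6\le\operatorname{tr}(\mathcal K\mathcal K^*)^3$. By Hölder's inequality, our sum is

$$\ll t^\varepsilon N(M/N)^{5/6}\big(\operatorname{tr}(\mathcal K\mathcal K^*)^3\big)^{1/6}.\tag{6.1}$$

Expanding the trace, we find

$$\operatorname{tr}(\mathcal K\mathcal K^*)^3\le\sum_{\mathbf n}\Big|\sum_me^{i\Theta_{\mathbf n}(m)}\Big|,\qquad\Theta_{\mathbf n}(m)=\sum_{i=1}^6(-1)^i\psi\Big(\frac{m+h_i}{n_i}\Big).$$

Here $\mathbf n\in[N,2N]^6$ satisfies $\sum(-1)^in_i=0$. The shifts $h_i=O(N)$ depend only on $\mathbf n$, and $m$ runs over an interval. By (4.3),

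$$\Theta_{\mathbf n}''(m)=\frac X{M^2}\Big(\sum(-1)^i\chi_m(n_i/N)+O(N/M)\Big).$$

The function $\chi_m(x)$ differs by $o(1)$ in $C^3[1,2]$ from $c_m\sqrt x$, with $c_m\asymp1$.

Apply Lemma 6 for each $m$. The number of pairs $(m,\mathbf n)$ with $|\Theta''_{\mathbf n}(m)|\le X^{2/3}M^{-2}$ is then

$$\ll t^\varepsilon MN^5\big(N^{-2}+X^{-1/3}+N/M\big).$$

We estimate these terms trivially.

For the other terms fix $\mathbf n$. By (4.2), $\Theta_{\mathbf n}''$ is a semi-algebraic function of bounded complexity. So the remaining $m$ fall into $O(\log t)$ intervals, on each of which $|\Theta_{\mathbf n}''|\asymp\mu$ for some $\mu$ with $X^{2/3}M^{-2}\le\mu\ll XM^{-2}$. The second derivative test [25, Theorem 5.9] bounds each of these sums by

$$O(M\mu^{1/2}+\mu^{-1/2})=O(X^{1/2}+MX^{-1/3}).$$

There are $O(N^5)$ vectors $\mathbf n$. Inserting both estimates into (6.1) proves the lemma. $\square$

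*Proof of Theorem 3.* Let $t\ge\nu_f^{4/3}$, and take

$$\Lambda=\Lambda_f,\qquad F=\max(t^{18/25},\,\nu_ft^{2\varepsilon_0}),\qquad L=F^{7/9}t^{-1/2}.$$

Then $\nu_f^{1/20}\le t^{3/50}\le L\le t^{1/10}$.

We first check that $\sum_{\ell\le L}\tau_f(\ell)^2\gg Lt^{-\varepsilon}$. If $L\le\nu_f^2$ and $f$ is not exceptional, this holds by definition. If $L\ge\nu_f^2$, which is the case when $t\ge\nu_f^{34}$, it holds for every $f$. Indeed, the generating series is $\zeta(s)L(s,\mathrm{sym}^2f)/\zeta(2s)$. A smoothed sum therefore has main term $\gg L\nu_f^{-\varepsilon}$ by [10], and error $O((L\nu_f)^{1/2+\varepsilon})$ by convexity.

We also have $\sum_{\ell\le L}\tau_f(\ell)^4\ll Lt^\varepsilon$. This follows from (1.3) and Li's bound [19], $L(1+\varepsilon,\mathrm{sym}^2f\times\mathrm{sym}^2f)\ll\nu_f^\varepsilon$. Put $\xi_\ell=\operatorname{sgn}\tau_f(\ell)$ for $\ell\le L$. Hölder's inequality then gives $\mathcal A_f\gg Lt^{-\varepsilon}$.

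Now $\Xi(n)\ll t^\varepsilon Ln^{-1/2}$, and $\Xi$ is supported on $n\le L^2$. Insert Lemma 9 into Lemma 7, recalling that $M=Nt^2/X^2$. Each resulting term increases with $N$ and decreases with $X$, and the sum over $e$ costs a logarithm. Hence

$$|H_f(\tfrac12+it)|^2\ll t^\varepsilon\bigg(\frac FL+\frac{tL}{F^{1/2}}\Big(\frac1{L^4}+\frac1{F^{1/3}}+\frac{F^2}{t^2}+\frac{F^{5/2}}{L^2t^2}\Big)^{1/6}\bigg).$$

Since $t^{18/25}\le F\le t^{18/23}$, the largest of the four inner terms is $F^{-1/3}$. The right side is therefore $\ll t^{1/2+\varepsilon}F^{2/9}$, which is (1.7).

It remains to count the exceptional forms with $K<\nu_f\le2K$, for large $K$. Their symmetric squares are cuspidal on $\mathrm{GL}_3$ by [7], distinct by [22], and of conductor $O(K^2)$. For squarefree $n$, the $n$-th coefficient of $\mathrm{sym}^2f$ is $\tau_f(n^2)$. Thus the large sieve of Thorner and Zaman [24] gives, for any set $\mathcal N$ of squarefree integers up to $Z$,

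$$\sum_{K<\nu_f\le2K}\Big|\sum_{n\in\mathcal N}\tau_f(n^2)\Big|^2\ll(KZ)^\varepsilon(Z+K^{A_0})\,|\mathcal N|,\tag{6.2}$$

with an absolute constant $A_0$.

If $f$ is exceptional, there is a power of two $L_0\in[\frac12K^{1/20},4K^2]$ such that

$$\sum_{p\le L_0}\tau_f(p)^2\le2L_0/\log^2L_0.$$

Fix $L_0$, and an absolute integer $j$ such that $Z=L_0^j\ge K^{A_0}$. Split the primes up to $L_0$ into $j$ sets of nearly equal size, independently of $f$. Since $\tau_f(p^2)=\tau_f(p)^2-1$, the sum of $\tau_f(p^2)$ over each set has modulus $\gg L_0/\log L_0$.

Let $\mathcal N$ consist of the products of one prime from each set. For these $f$, the inner sum in (6.2) has modulus $\gg Z(\log Z)^{-j}$. So there are $O(K^\varepsilon)$ such forms for each of the $O(\log K)$ values of $L_0$. Summation over dyadic ranges of $\nu_f$ completes the proof. $\square$

## 7. Discussion

The statement one would most like is $H_f(\frac12+it)\ll(\nu_f+t)^{1/3-\delta}$ for all $f$ and all $t\ge0$. We have not proved it, and our method meets two separate obstacles.

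The first concerns the exceptional forms in the range $\nu_f^{4/3}<t<\nu_f^{3/2-\delta}$. If $\tau_f(p)$ is close to $0$ for nearly all small primes, the amplifier must be supported on squares. The matrix $\mathcal K$ of Lemma 9 is then too sparse for its norm to give the required saving. A fixed zero-free half-plane for the symmetric square $L$-functions would leave only finitely many exceptional forms, and (1.7) would then hold for every form.

The second appears as $t$ decreases towards $\nu_f$. The gain in Lemma 9 comes from averaging over about $(t/F)^2$ blocks, while $F$ cannot be smaller than $\nu_f$. When $t\ll\nu_f$ no such average is left, and a further idea is needed.
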